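\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\Inn}{{\operatorname{Inn}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\Ker}{{\operatorname{Ker}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\tr}{{\operatorname{tr}}}
\newcommand{\PSL}{{\operatorname{L}}}
\newcommand{\PSU}{{\operatorname{U}}}
\newcommand{\PSp}{{\operatorname{S}}}
\newcommand{\OO}{{\operatorname{O}}}
\newcommand{\SO}{{\operatorname{SO}}}
\newcommand{\Spin}{{\operatorname{Spin}}}
\newcommand{\tN}{\widetilde{N}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

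\begin{document}

\title[The Commutator Width of Finite Groups]
{Lifting Products of Commutators and the Commutator Width of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every element of the derived subgroup of a finite $d$-generator
group is a product of $d+1$ commutators, and of $d$ commutators if the group is
solvable. Both bounds are attained for every $d \geq 2$. The previous general
bound, due to Nikolov and Segal, was cubic in $d$. The upper bounds come from a
lifting theorem for generating tuples, and the extra commutator is forced by a
lifting obstruction at the prime $2$.
\end{abstract}

\maketitle

\section{Introduction}

The {\it commutator width} of a group $G$ is the least $k$ such that every
element of $G'$ is a product of $k$ commutators. For $d \geq 2$, let $f(d)$ be
the supremum of the commutator widths of the finite groups generated by $d$
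elements.

Nikolov and Segal \cite{NS1} proved that $f(d)$ is finite, in the paper in which
they solved Serre's problem on subgroups of finite index in profinite groups.
This finiteness is equivalent to the statement that the derived subgroup of a
finitely generated profinite group is closed. Their work leaves the problem of
finding $f(d)$, and as far as we know even its order of growth has not been
determined. We will show that $f(d) = d+1$.

Our first result is a lifting theorem. For a tuple $a = (a_1, \ldots ,a_{2k})$ of
group elements, write $\langle a \rangle$ for the subgroup generated by its
entries, and put
$$w(a) = [a_1,a_2][a_3,a_4] \cdots [a_{2k-1},a_{2k}].$$

\begin{theorem}\label{main1}
Let $G$ be a finite group generated by $d$ elements, and let $K$ be a normal
subgroup with $[K,G] = K$. Assume that either

{\rm (i)} $k \geq d+1$, or

{\rm (ii)} $k \geq d$ and $G$ is solvable.\\
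Let $a \in G^{2k}$ satisfy $G = K\langle a \rangle$, and let $g \in Kw(a)$. Then
there are $x_i \in Ka_i$, $1 \leq i \leq 2k$, such that $w(x) = g$ and
$\langle x \rangle = G$.
\end{theorem}

The model for this statement is the theorem of Guralnick and Tiep
\cite[Theorem 1.1]{GT} on lifting generating tuples with prescribed product
through Frattini covers with kernel of odd order. In Theorem \ref{main1} the
kernel may have even order, and it need not be solvable or lie in the Frattini
subgroup. The theorem gives the upper bounds in our main result.

\begin{theorem}\label{main2}
Let $d \geq 2$.

{\rm (i)} Let $G$ be a finite group generated by $d$ elements and let
$H \lhd G$. Every element of $[H,G]$ is a product of $d+1$ commutators $[h,y]$
with $h \in H$, $y \in G$. If $G$ is solvable, then $d$ such commutators suffice.

{\rm (ii)} There is a finite $d$-generator group of commutator width $d+1$, and
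a finite solvable $d$-generator group of commutator width $d$.
\end{theorem}

The earlier upper bounds known to us, for a finite $d$-generator group $G$, are
as follows:

\begin{enumerate}
\item $d$ if $G$ is nilpotent (Stroud, see \cite[\S1]{NS2});
\item a function of $d$ and the Fitting height if $G$ is solvable \cite{Ha};
\item $72d+46$ if $G$ is solvable \cite{Se};
\item $12d^3+O(d^2)$ in general, also for $[H,G]$ \cite[Theorem 1.7]{NS1}.
\end{enumerate}

The later paper \cite{NS2} has a new proof of finiteness, but no smaller bound
for $f(d)$. See \cite{BM} for the commutator width of free nilpotent and free
metabelian groups. We mention two consequences of our results.

\begin{cor}\label{prof}
The free profinite group of rank $d \geq 2$ has commutator width $d+1$, and the
free prosolvable group of rank $d$ has commutator width $d$. In any
$d$-generator profinite group $G$, every element of $\gamma_n(G)$ is a product
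of $(d+1)^{n-1}$ commutators $[y_1, \ldots ,y_n]$.
\end{cor}

\begin{cor}\label{schur}
Let $G$, $d$ and $k$ be as in Theorem \ref{main1}, and let $\Sigma$ be a closed
oriented surface of genus $k$. Every element of $H_2(G,\ZZ)$ is the image of the
fundamental class under some epimorphism $\pi_1(\Sigma) \to G$.
\end{cor}

The main idea is taken from \cite[\S2]{GT}. Lifts of generators through the
Frattini subgroup are still generators, so a product can be corrected by linear
algebra. This reduces the problem to a minimal noncentral normal subgroup $N$.
If $N$ is solvable, then either it is abelian, or its nonlinear characters are
fully ramified. In the second case much depends on whether $G/Z(N)$ splits over
$N/Z(N)$. Our examples of width $d+1$ exploit a sign coming from an
extraspecial $2$-group, as do the examples in \cite[\S6]{GT}. From Segal
\cite{Se} and Nikolov and Segal \cite{NS1} we take the induction over subgroups
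minimal subject to $[N,G] = N \neq 1$, and the plan of showing that solutions
outnumber non-generating tuples. They solve equations in which one entry of each
commutator is a conjugate of a given generator. We let both entries vary, which
makes an exact character formula available.

In \S2 we prove this formula and reduce Theorem \ref{main1} to a single chief
factor. Abelian chief factors are treated in \S3, which completes the solvable
case, and non-abelian ones in \S4. In \S5 we deduce the upper bounds and the
corollaries, and we give the solvable examples. The groups of width $d+1$ are
constructed in \S6. The classification of finite simple groups enters only
through \S4. In particular, it is not needed for the solvable case or for
Theorem \ref{main2}(ii).

We write ${}^xy = xyx^{-1}$ and $[x,y] = xyx^{-1}y^{-1}$, and we multiply tuples
entrywise. Simple groups are named as in \cite{Atlas}.

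\section{Lifting Products of Commutators}

Let $N$ be a finite normal subgroup of a group $X$, let $a \in X^{2k}$, and let
$g \in Nw(a)$. A {\it lift} of $a$ is a tuple $ua$ with $u \in N^{2k}$, and a
{\it solution} is a lift $x$ with $w(x) = g$.

Suppose that $\chi \in \Irr(N)$ is $\langle a \rangle$-invariant. Choose a
unitary representation $\rho$ affording $\chi$, and unitary matrices $A_i$ with
$\rho({}^{a_i}n) = A_i\rho(n)A_i^{-1}$ for all $n \in N$. Put
$$\theta_\chi = \frac{1}{\chi(1)}\tr\left(w(A)^{-1}\rho(w(a)g^{-1})\right).$$
Then $|\theta_\chi| \leq 1$, and $\theta_\chi = 1$ for the principal character.
The next lemma is a relative form of the Frobenius formula. For $g = 1$ it is
essentially a result of Turaev \cite{Tv}, who used it to lift homomorphisms from
surface groups of large genus.

\begin{lemma}\label{count}
The number of solutions is
$$|N|^{2k-1}\sum_{\chi}\frac{\theta_\chi}{\chi(1)^{2k-2}},$$
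where $\chi$ runs over the $\langle a \rangle$-invariant irreducible characters
of $N$.
\end{lemma}

\begin{proof}
Let $\rho$ afford $\chi \in \Irr(N)$, and let $M_\rho$ be the average of
$\rho(w(ua)w(a)^{-1})$ over $u \in N^{2k}$. Expanding the regular character, we
see that the number of solutions is
$$|N|^{2k-1}\sum_{\chi \in \Irr(N)}\chi(1)\,\tr\left(M_\rho\,\rho(w(a)g^{-1})\right).$$
So it suffices to prove that $M_\rho = \chi(1)^{-2k}w(A)^{-1}$ if $\chi$ is
invariant, and $M_\rho = 0$ otherwise.

For $b,c \in X$ and $u,v \in N$ we have
$$[ub,vc][b,c]^{-1} = u \cdot {}^bv \cdot {}^{bcb^{-1}}u^{-1} \cdot {}^{[b,c]}v^{-1}.$$
Apply $\rho$. By Schur's lemma, the average over $u$ is zero unless $bcb^{-1}$
fixes $\chi$, and the average over $v$ is zero unless $[b,c]b^{-1}$ fixes
$\chi$. These two elements generate $\langle b,c \rangle$. Now $w(ua)w(a)^{-1}$
is a product of $k$ such expressions in independent variables, the $i$th being
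conjugated by $w(a_1, \ldots ,a_{2i-2})$. If $\chi$ is not invariant, take the
least $i$ for which $\langle a_{2i-1},a_{2i} \rangle$ does not fix $\chi$. The
$i$th factor then has average zero, so $M_\rho = 0$.

If $\chi$ is invariant, then $\rho(w(ua)w(a)^{-1}) = w(\rho(u)A)w(A)^{-1}$. For
an invertible matrix $Y$, the average of $[\rho(u_1)A_1,Y]$ over $u_1 \in N$ is
$\chi(1)^{-1}\tr(Y)Y^{-1}$. By the Schur orthogonality relations, the average of
this over $Y = \rho(u_2)A_2$, $u_2 \in N$, is the scalar $\chi(1)^{-2}$. The same
holds for each of the $k$ commutators.
\end{proof}

The abelian case is the analogue of \cite[Lemma 2.2]{GT}.

\begin{lemma}\label{abelian}
If $N$ is abelian, then $u \mapsto w(ua)w(a)^{-1}$ is a homomorphism
$N^{2k} \to N$ with image $[N,\langle a \rangle]$.
\end{lemma}

\begin{proof}
The map is a product of conjugates of the $u_i^{\pm 1}$ by fixed elements, so it
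is a homomorphism. The invariant characters are those of
$N/[N,\langle a \rangle]$, and $\theta_\chi = \chi(w(a)g^{-1})$ for them. By
Lemma \ref{count}, a solution exists exactly when
$gw(a)^{-1} \in [N,\langle a \rangle]$.
\end{proof}

The next lemma is standard, cf. \cite[\S4]{NS1}.

\begin{lemma}\label{minimal}
Let $G$ be a finite group, and let $N$ be minimal among the nontrivial normal
subgroups of $G$ with $[N,G] = N$. Let $Z$ be the intersection of $N$ with the
hypercentre of $G$. Then $N/Z$ is a noncentral chief factor, every normal
subgroup of $G$ properly contained in $N$ lies in $Z$, and
$Z \leq Z(N) \cap \Phi(G)$.
\end{lemma}

\begin{proof}
If $L < N$ is normal in $G$, then by minimality the series
$L \geq [L,G] \geq [L,G,G] \geq \cdots$ reaches $1$, and so $L \leq Z$. Since
$[N,G] = N \neq 1$, it follows that $Z < N$ and that $N/Z$ is a noncentral chief
factor. The hypercentre centralizes the last term of the lower central series,
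so $[Z,N] = 1$. Finally, suppose $G = MZ$ for a subgroup $M$. Then $M \cap N$ is
normal in $G$ and $N = (M \cap N)Z$. Hence $M \cap N = N$ and $M = G$.
\end{proof}

We now begin the proof of Theorem \ref{main1}, by induction on $|K|$. The case
$K = 1$ is trivial. Otherwise choose $N \leq K$ and $Z$ as in Lemma
\ref{minimal}.

Suppose first that $L = [Z,G] \neq 1$. By induction applied to $G/L$, we may
assume that $G = L\langle a \rangle$ and $g \in Lw(a)$. As $L \leq \Phi(G)$, we
have $G = \langle a \rangle$. Lemma \ref{abelian} gives $u \in Z^{2k}$ with
$w(ua) = g$, and $ua$ generates $G$ because $Z \leq \Phi(G)$.

Suppose instead that $Z \leq Z(G)$. Then $N$ is a minimal noncentral normal
subgroup, and we apply induction to $G/N$. It remains to find a solution that
generates $G$ in the following situation:

\smallskip
$(*)$ {\it $G$ is a finite $d$-generator group, $N$ and $Z$ are as in Lemma
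\ref{minimal}, $Z \leq Z(G)$, $a \in G^{2k}$, $G = N\langle a \rangle$, and
$g \in Nw(a)$.}
\smallskip

Assume $(*)$ and put $V = N/Z$. Multiplying a lift by an element of $Z^{2k}$
affects neither the value of $w$ nor the property of generating $G$. We
therefore count lifts modulo $Z$. Call a subgroup $M$ a {\it complement} if
$MN = G$ and $M \cap N = Z$. Each complement contains exactly one lift of $a$
modulo $Z$.

Let $c$ be the number of complements, and fix generators $g_1, \ldots ,g_d$ of
$G$. A complement $M$ is determined by the unique $(v_i) \in V^d$ for which the
elements $v_ig_i$ lie in $M/Z$. The trivial tuple does not occur, so
\begin{equation}\label{comp}
  c < |V|^d.
\end{equation}

\section{Solvable Groups}

We need the following theorem of Dade \cite{Da}, of which a full proof is given
by Turull \cite{Tu}.

\begin{theorem}\label{dade}
Let $r$ be a prime, $P$ a normal $r'$-subgroup of a finite group $X$, and $R$ an
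$r$-subgroup with $PR \lhd X$. Let $\chi \in \Irr(P)$ be $X$-invariant, with
Glauberman correspondent $\chi^* \in \Irr(C_P(R))$. Then the character triples
$(X,P,\chi)$ and $(N_X(R),C_P(R),\chi^*)$ are isomorphic. In particular, $\chi$
extends to $X$ if $\chi^*$ extends to $N_X(R)$.
\end{theorem}

\begin{prop}\label{solv}
Assume $(*)$ with $V$ abelian. If $k \geq d+1$, or if $k \geq d$ and $G$ is
solvable, then some solution generates $G$.
\end{prop}

\begin{proof}
1) Let $s$ be the number of solutions modulo $Z$. If a lift $x$ does not
generate $G$, then $\langle x \rangle Z$ is a proper subgroup whose intersection
with $N$ is normal in $G$. So it is a complement. Hence we are done if $s > c$.

The group $V$ is an elementary abelian $p$-group for some prime $p$, and
$N' \leq Z$. Since $[N,G] = N$, the group $N/N'$ is the product of the $d$
subgroups $[N/N',g_i]$. Each of these is a homomorphic image of $V$, because $Z$
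is central. Thus $N/N'$ is elementary abelian and
\begin{equation}\label{abpart}
  |N:N'| \leq |V|^d.
\end{equation}
If $N$ is abelian, then Lemma \ref{abelian} gives
$s = |V|^{2k}/|N| \geq |V|^{2k-d} \geq |V|^d > c$. So assume that $N' \neq 1$.

\smallskip
2) Let $q = |\End_G(V)|$, so that $|V|$ is a power of $q$. Commutation is a
biadditive map $V \times V \to N'$, so $N'$ is an elementary abelian $p$-group.
Composing this map with the nontrivial characters of $N'$, we get $|N'|-1$
distinct nonzero $G$-invariant bilinear forms on $V$. They are nondegenerate,
since $V$ is irreducible. Hence $V \cong V^*$ and $|N'| \leq q$.

Nondegeneracy also shows that each character of $Z$ which is nontrivial on $N'$
is fully ramified in $N$, cf. \cite[Proposition 2.1(i)]{GT}. So $N$ has exactly
$|Z|-|Z:N'|$ nonlinear irreducible characters. They have degree $|V|^{1/2}$ and
vanish outside $Z$, and therefore they are $G$-invariant. The only $G$-invariant
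linear character is $1_N$. By Lemma \ref{count},
\begin{equation}\label{est}
  s = \frac{|V|^{2k-1}}{|Z|}\Big(1+|V|^{1-k}\sum_{\chi(1) > 1}\theta_\chi\Big)
  \geq |V|^k\Big(\frac{|V|^{k-1}}{|Z|}-1+\frac{1}{|N'|}\Big),
\end{equation}
with equality only if $\theta_\chi = -1$ for every nonlinear $\chi$.

If $k \geq d+1$, then $|Z| \leq q|V|^{d-1} \leq |V|^{k-1}$ by \eqref{abpart}.
Hence $s \geq |V|^k/q \geq |V|^d > c$, as required.

\smallskip
3) From now on $G$ is solvable and $k \geq d$. Fix a nonlinear
$\chi \in \Irr(N)$ and put $P = N/\Ker(\chi)$. Then $Z(P)$ is cyclic and
$P/Z(P) = V$. Let $A$ be the group of automorphisms of $P$ induced by $G$. It
centralizes $Z(P)$ and contains $\Inn(P) \cong V$. The automorphisms of $P$ that
are trivial on $Z(P)$ and on $V$ correspond to $\Hom(V,Z(P))$, which has order
$|V|$, so they are all inner. Thus the nontrivial solvable group $A/\Inn(P)$
acts faithfully and irreducibly on $V$.

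A minimal normal subgroup of $A/\Inn(P)$ is then an $r$-group for a prime
$r \neq p$. Let $R$ be a Sylow $r$-subgroup of its preimage in $A$, and put
$B = N_A(R)$. Since $C_V(R) = 1$, the Frattini argument gives
$A = \Inn(P) \rtimes B$. So the preimage $M$ of $B$ in $G$ is a complement.
Moreover, $C_P(R) = Z(P)$, and the normalizer of $R$ in $P \rtimes B$ is
$Z(P) \times B$. By Theorem \ref{dade}, $\chi$ extends to $P \rtimes B$. Let
$\rho$ be a unitary representation affording an extension.

\smallskip
4) Since a complement exists, $c = |Z^1(G/N,V)|$. This is a power of $q$, so
\eqref{comp} improves to $c \leq |V|^d/q$. Consider the exact sequence of
$G/N$-modules
$$0 \to V^* \to (N/N')^* \to (Z/N')^* \to 0.$$
The middle term has no nonzero fixed points, and the action on the last term is
trivial. Hence $(Z/N')^*$ embeds in $H^1(G/N,V^*) \cong H^1(G/N,V)$, which has
order $c/|V|$. It follows that $|Z| \leq qc/|V| \leq |V|^{d-1}$, and so the right
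side of \eqref{est} is at least $|V|^k/q \geq c$.

Suppose that no solution generates $G$. Then $s = c$, every complement contains
a solution, and equality holds in \eqref{est}. Replacing $a$ by one of its lifts
does not change the set of solutions, so we may assume that $a$ is a solution
lying in $M$. Let $b_i$ and $b$ be the images in $B$ of $a_i$ and of $g = w(a)$.
Taking $A_i = \rho(b_i)$ in the definition of $\theta_\chi$, we get
$$-1 = \theta_\chi = \tr(\rho(b)^{-1})/\chi(1).$$
Thus $\rho(b)$ is the scalar $-1$. As $\rho$ is faithful on $P$, the element $b$
centralizes $P$. But $B \leq \Aut(P)$, so $b = 1$, a contradiction.
\end{proof}

This proves Theorem \ref{main1} for solvable groups.

\section{Non-abelian Chief Factors}

In this section $S$ is a finite non-abelian simple group and $T$ is its
universal covering group. We use two consequences of the classification.

\begin{theorem}\label{cfsg}
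{\rm (i)} Unless $S$ is $\AAA_6$, $\AAA_7$, $\PSL_3(4)$ or $\PSU_4(3)$, every
noncentral element of $T$ is a commutator.

{\rm (ii)} If $\alpha,\beta \in \Aut(S)$, then more than half of the pairs in
$S\alpha \times S\beta$ generate a subgroup containing $S$.
\end{theorem}

Part (i) is due to Liebeck, O'Brien, Shalev and Tiep \cite{LOST}. Part (ii) is
the bound $53/90$ of Menezes, Quick and Roney-Dougal \cite{MQR} for the
conditional probability of generating an almost simple group by two elements.
(The group $\langle S,\alpha,\beta \rangle$ is $2$-generated by \cite{DL}, and
the number of generating pairs above a generating pair of its quotient by $S$
does not depend on that pair \cite{Ga2}.) In particular $S$ is $2$-generated, so
$|\Aut(S)| \leq |S|^2$.

\begin{lemma}\label{zeta}
If $\Out(S)$ is not cyclic, or if $S = \AAA_7$, then
$$\eta := \sum_{1_T \neq \chi \in \Irr(T)}\chi(1)^{-2} \leq 0.99.$$
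\end{lemma}

\begin{proof}
First let $S$ be one of $\AAA_6$, $\AAA_7$, $\PSL_3(4)$, $\PSU_4(3)$,
$\PSU_6(2)$, $\OO_8^+(2)$, ${}^2E_6(2)$. Here we read the degrees from
\cite{Atlas}. The nonprincipal degrees of $6 \cdot \AAA_6$ are
$3,4,5,6,8,9,10,12,15$, with multiplicities $4,2,2,6,4,3,3,4,2$, and so
$\eta < 0.983$. For the other six groups $\eta < 0.7$.

In all remaining cases $S$ is of Lie type and $T$ is the corresponding group of
simply connected type. Since $\Out(S)$ is not cyclic, $S$ appears in the table
below and satisfies the condition in the second column. The last row covers
$\OO_{2n+1}(q)$ with $n \geq 3$ and $q$ an odd square, $\OO^{\pm}_{2n}(q)$ with
$n \geq 4$ and $q \geq 3$, and the groups $E_6(q)$, ${}^2E_6(q)$, $E_7(q)$. There
$r$ is the untwisted rank. The number $D$ is a lower bound for the nonprincipal
degrees of $T$.
$$\begin{array}{l|l|l|l}
S & \mbox{condition} & |\Irr(T)| \leq & D \\ \hline
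\PSL_2(q) & q \geq 25 \mbox{ odd} & q+4 & (q-1)/2 \\
\PSL_n(q),~n \geq 3 & q \geq 3 & 2.5\,q^{n-1} & q^{n-1}-1 \\
\PSU_n(q),~n \geq 3 & q^{n-1} \geq 25 & 8.26\,q^{n-1} & (q^n-q)/(q+1) \\
\PSp_{2n}(q),~n \geq 2 & q \geq 9 \mbox{ odd} & 10.8\,q^n & (q^n-1)/2 \\
\mbox{others} & q^r \geq 64 & 27.2\,q^r & q^r
\end{array}$$
(For unitary groups, note that $\Out(S)$ is cyclic when $\gcd(n,q+1) = 1$.) The
first row comes from the character table of $\mathrm{SL}_2(q)$. The other class
number bounds are from \cite{FG}, and the values of $D$ follow from the
Landazuri--Seitz bounds \cite[Table 5.3.A]{KL}. In every row
$\eta \leq |\Irr(T)|/D^2 < 0.9$.
\end{proof}

\begin{prop}\label{two}
Let $T$ be normal in a group $X$, let $a \in X^4$, and let $g \in Tw(a)$. Then
there are at least $|T|^2|Z(T)|^2/2$ tuples $x$ with $x_i \in Ta_i$ and
$w(x) = g$.
\end{prop}

\begin{proof}
If Lemma \ref{zeta} applies, then Lemma \ref{count} gives at least $|T|^3/100$
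solutions. This is enough, since $|S| \geq 60|Z(T)|$ for these groups.

Otherwise $\Out(S)$ is cyclic, and $S$ is none of the four exceptions in Theorem
\ref{cfsg}(i). An automorphism of the free group of rank $4$ that fixes the word
$w$ transforms $a$ into a tuple with the same number of solutions. These
automorphisms induce all of $\mathrm{Sp}_4(\ZZ)$ on $\ZZ^4$
\cite[Chapter 6]{FM}, and $\mathrm{Sp}_4(\ZZ)$ is transitive on primitive
vectors. We may therefore assume that $a_3$ and $a_4$ have trivial image in the
cyclic group $\Out(T) = \Out(S)$. After multiplying them by elements of $T$, we
may assume that they centralize $T$. With $x_3 = ua_3$ and $x_4 = va_4$, the
equation becomes
$$[u,v] = [x_1,x_2]^{-1}g[a_3,a_4]^{-1}.$$
The right side lies in $T$. By Lemma \ref{count}, applied with $k = 1$ in
$X/Z(T)$, the proportion of pairs $(x_1,x_2)$ for which it lies in $Z(T)$ is at
most $|\Irr(S)|/|S| \leq 1/2$. For each of the other pairs, Theorem
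\ref{cfsg}(i) gives a choice of $(u,v)$, and hence at least $|Z(T)|^2$ choices.
\end{proof}

\begin{prop}\label{nonab}
Assume $(*)$ with $V$ non-abelian. If $k \geq d+1$, then some solution generates
$G$.
\end{prop}

\begin{proof}
Here $d \geq 2$, so $k \geq 3$. Write $V = S_1 \times \cdots \times S_m$ with
$S_i \cong S$. Call a lift $x$ {\it full} if the normalizer of $S_1$ in
$\langle x \rangle$ induces every inner automorphism of $S_1$. In 1)--3) we show
that
\begin{equation}\label{full}
  \mbox{there are at least } \frac{|V|^{2k-1}}{4|S|}
  \mbox{ full solutions modulo } Z.
\end{equation}

1) By Lemma \ref{minimal}, $N$ is perfect. Its universal covering group is
$\tN = T_1 \times \cdots \times T_m$ with $T_i \cong T$, and we identify $T_1$
with $T$. Let $F$ be free on $y_1, \ldots ,y_{2k}$, and put $\partial = w(y)$.
Through $y_i \mapsto a_i$, the group $F$ acts on $N$, and hence on $\tN$. It
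permutes the $T_i$ transitively. We obtain a homomorphism
$\tN \rtimes F \to G$, and we choose a preimage $e \in \tN\partial$ of $g$.

A {\it section} is a homomorphism $\sigma : F \to \tN \rtimes F$ that splits the
projection onto $F$. There are $|\tN|^{2k}$ sections. Each one gives a lift of
$a$, namely the image in $G$ of $(\sigma(y_i))$, and this lift is a solution if
$\sigma(\partial) = e$. We call $\sigma$ full if the lift is full.

Let $F_1$ be the stabilizer of $T_1$ in $F$. It is free of rank $m(2k-1)+1$. Let
$\tau : \tN \rtimes F_1 \to T \rtimes F_1$ be the quotient map with kernel
$T_2 \times \cdots \times T_m$. Each section $\sigma$ gives a section
$\sigma_1 = \tau \circ \sigma|_{F_1}$ of $T \rtimes F_1$. We claim that every
section of $T \rtimes F_1$ arises from exactly $|T|^{m-1}$ sections $\sigma$.

To see this, write $\sigma(y) = \delta_1(y) \cdots \delta_m(y)\,y$ with
$\delta_i(y) \in T_i$. Choose $t_i \in F$ with ${}^{t_i}T_i = T_1$ and $t_1 = 1$,
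so that $F$ is the union of the cosets $F_1t_i$. Then
$$\delta_1(yt_i) = \delta_1(y) \cdot {}^y\delta_1(t_i) \quad (y \in F_1), \qquad
  \delta_1(t_iy) = \delta_1(t_i) \cdot {}^{t_i}\delta_i(y) \quad (y \in F).$$
So $\sigma$ is determined by $\sigma_1$ and
$\delta_1(t_2), \ldots ,\delta_1(t_m)$. There are $|T|^{2km} = |\tN|^{2k}$
possibilities for these data, so each occurs exactly once. This proves the
claim.

\smallskip
2) Regard $F$ as the fundamental group of an oriented surface of genus $k$ with
one boundary curve $\partial$. Then $F_1$ is the fundamental group of a
connected $m$-sheeted cover. This cover has one boundary curve for each cycle of
$\partial$ on $\{T_1, \ldots ,T_m\}$. Let the cycle lengths be
$l_1, \ldots ,l_b$. The genus $h$ of the cover satisfies $2-2h-b = m(1-2k)$, so
$h \geq k \geq 3$. By the classification of surfaces,
$$F_1 = \langle \alpha_1, \ldots ,\alpha_{2h},\gamma_1, \ldots ,\gamma_b \mid
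   w(\alpha) = \gamma_1 \cdots \gamma_b \rangle,$$
where $\gamma_j = u_j\partial^{l_j}u_j^{-1}$ and $u_j \in F$ carries a member of
the $j$th cycle to $T_1$.

For $z \in \tN\partial$, let $C_j(z) \subseteq T\gamma_j$ be the $T$-conjugacy
class of $\tau(u_jz^{l_j}u_j^{-1})$. This element records the product of the
coordinates of $z$ around the $j$th cycle. As usual in wreath products, two
elements of $\tN\partial$ are $\tN$-conjugate if and only if they have the same
classes $C_1, \ldots ,C_b$. Also, the $b$ cycle products of a uniformly random
$z$ are independent and uniformly distributed. Writing $\mathcal{C}$ for the
$\tN$-class of $e$, we get
$$\frac{|\mathcal{C}|}{|\tN|} = \prod_{j=1}^b\frac{|C_j(e)|}{|T|}.$$
Since $\sigma(u_j) \in \tN u_j$, we have
$\sigma_1(\gamma_j) \in C_j(\sigma(\partial))$. Hence
$\sigma(\partial) \in \mathcal{C}$ if and only if
$\sigma_1(\gamma_j) \in C_j(e)$ for all $j$.

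\smallskip
3) We construct sections $\sigma_1$ as follows. Choose the image of each
$\gamma_j$ in $C_j(e)$. Choose the images of $\alpha_5, \ldots ,\alpha_{2h}$ so
that those of $\alpha_5$ and $\alpha_6$ generate a group inducing all inner
automorphisms of $S_1$. By Theorem \ref{cfsg}(ii), there are at least
$|T|^{2h-4}/2$ ways to do this. Finally, use Proposition \ref{two} to choose the
images of $\alpha_1, \ldots ,\alpha_4$ so that the relation holds.

There are $|T|^{2h+b-1}$ sections of $T \rtimes F_1$ in all. So by 1) and 2), the
proportion of sections $\sigma$ that are full and satisfy
$\sigma(\partial) \in \mathcal{C}$ is at least
$$\frac{1}{|T|^{2h+b-1}} \cdot \prod_{j=1}^b|C_j(e)| \cdot \frac{|T|^{2h-4}}{2}
  \cdot \frac{|T|^2|Z(T)|^2}{2}
  = \frac{|\mathcal{C}|}{|\tN|} \cdot \frac{|Z(T)|}{4|S|}.$$
Conjugation by $\tN$ preserves fullness. Hence at least
$|\tN|^{2k-1}|Z(T)|/(4|S|)$ full sections satisfy $\sigma(\partial) = e$.

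Since $F$ is transitive on the $T_i$, the index of $[Z(\tN),F]$ in $Z(\tN)$ is at
most $|Z(T)|$. By Lemma \ref{abelian}, each class of sections modulo $Z(\tN)$
contains at most $|Z(\tN)|^{2k-1}|Z(T)|$ sections with $\sigma(\partial) = e$. As
$\tN/Z(\tN) = V$, this proves \eqref{full}.

\smallskip
4) It remains to count the full lifts $x$ that do not generate $G$. For such an
$x$, put $Y = \langle x \rangle Z/Z$ and $R = Y \cap V$. Then $R < V$. The
projection of $R$ to $S_1$ is normal in $S_1$, and $Y$ is transitive on the
$S_i$. So either $R = 1$ or $R$ is a subdirect product of the $S_i$. By
\eqref{comp}, the first case accounts for fewer than $|V|^d \leq |V|^{k-1}$ lifts
modulo $Z$. This finishes the proof if $m = 1$.

In the second case $m \geq 2$, and $R$ is a product of full diagonal subgroups,
one for each part of a $G$-invariant partition of $\{S_1, \ldots ,S_m\}$ into
$n \leq m/2$ parts. The partition is determined by the part containing $S_1$, so
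there are at most $2^{m-1}$ choices for it. Given the partition, there are at
most $|\Aut(S)|^{m-n} \leq |S|^{2(m-n)}$ choices for $R$. Since $N_V(R) = R$, we
have $Y = N_{G/Z}(R)$, and this group contains $|S|^{2kn}$ lifts of $a$ modulo
$Z$. Now $2(m-n)+2kn \leq m(k+1)$. So the number of full lifts modulo $Z$ that do
not generate $G$ is at most
$$|V|^{k-1}+2^{m-1}|V|^{k+1} \leq 2^m|V|^{k+1}
  < \frac{|S|^{m-1}}{4}|V|^{k+1} \leq \frac{|V|^{2k-1}}{4|S|},$$
because $|S| \geq 60$ and $k \geq 3$. By \eqref{full}, some solution generates
$G$.
\end{proof}

Propositions \ref{solv} and \ref{nonab} complete the proof of Theorem
\ref{main1}.

\section{Commutator Width}

We can now prove Theorem \ref{main2}(i).

\begin{proof}
Let $G = \langle g_1, \ldots ,g_d \rangle$, and let $K$ be the last term of the
series $H \geq [H,G] \geq [H,G,G] \geq \cdots$, so that $[K,G] = K$. Let
$g \in [H,G]$. By the standard lemma that underlies the nilpotent case (see
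\cite[\S2]{NS1}), there are $h_i \in H$ with
$$g \in K[h_1,g_1] \cdots [h_d,g_d].$$
Apply Theorem \ref{main1} to $a = (h_1,g_1, \ldots ,h_d,g_d,1,1)$, omitting the
last two entries if $G$ is solvable. We obtain $g = w(x)$ with
$\langle x \rangle = G$. The odd-numbered entries of $x$ lie in $H$, since
$K \leq H$.
\end{proof}

To prove Corollary \ref{schur}, let $X$ be a Schur cover of $G$. The kernel
$H_2(G,\ZZ)$ lies in $X' \cap Z(X) \leq \Phi(X)$, so $X$ is $d$-generated. By the
preceding proof, each element $z$ of the kernel is $w(x)$ for a generating tuple
$x \in X^{2k}$. The image of $x$ in $G$ defines an epimorphism from
$\pi_1(\Sigma)$, and by Hopf's formula its homology class is $z$.

For the lower bounds, the next lemma allows us to consider generating tuples
only.

\begin{lemma}\label{force}
Let $X$ be a finite $d$-generator group with $d \geq 2$. Suppose that some
$z \in X'$ is not of the form $w(x)$ for any generating tuple $x \in X^{2k}$.
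Then there is a finite $d$-generator group $I \rtimes X$, with $I$ abelian, whose
commutator width exceeds $k$.
\end{lemma}

\begin{proof}
Choose a prime $\ell$ larger than $|X|$ and larger than the number of subgroups
of $X$. Let $I$ be the augmentation ideal of $\FF_\ell X$, and put
$G = I \rtimes X$. Write $X = F/R$ with $F$ free of rank $d$. By Gasch\"utz
\cite{Ga1}, $R/R'R^\ell \cong \FF_\ell \oplus (\FF_\ell X)^{d-1}$, and by
coprimality $F/R'R^\ell$ splits over this module. Hence $G$ is a quotient of $F$.

We have $I = [I,X] \leq G'$. If $Y < X$, then $\dim C_I(Y) = |X:Y|-1 > 0$, so
$[I,Y] \neq I$. By the choice of $\ell$, some $u \in I$ lies in none of these
subspaces $[I,Y]$. Suppose that $uz = w(y)$ with $y \in G^{2k}$. By hypothesis,
the image $Y$ of $\langle y \rangle$ in $X$ is a proper subgroup. But
$uz \in (IY)' = [I,Y]Y'$, so $u \in [I,Y]$, a contradiction.
\end{proof}

For the solvable examples, let $p$ be an odd prime and let $X$ be the free
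$d$-generator group of class $2$ and exponent $p$. Then $W = X/X'$ has dimension
$d$, and $X' = \Lambda^2W$. Suppose that $x \in X^{2k}$ generates $X$ and
$w(x) = 1$. Evaluation at the $x_i$ embeds $W^*$ in $\FF_p^{2k}$. The relation
$\sum_i x_{2i-1} \wedge x_{2i} = 0$ says that the image is totally isotropic for
the standard symplectic form. Hence $k \geq d$. Lemma \ref{force}, with $z = 1$
and $k = d-1$, now gives a solvable $d$-generator group of commutator width at
least $d$. By Theorem \ref{main2}(i), its width is exactly $d$.

\section{Examples of Width $d+1$}

Let $V \cong \FF_2^4$ be the group of diagonal matrices in $\SO(5)$. Together
with the even permutation matrices it generates $V \rtimes \AAA_5$, and $V$ is an
irreducible $\AAA_5$-module. Let $\Gamma$ and $E$ be the preimages of
$V \rtimes \AAA_5$ and $V$ in $\Spin(5)$. Then $E$ is extraspecial of order $2^5$
with centre $\{\pm 1\}$. The spin representation of $\Gamma$, of degree $4$,
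restricts to the unique nonlinear irreducible representation of $E$.

Let $\Pi = \langle t_1, \ldots ,t_{2k} \mid w(t) = 1 \rangle$, and fix an
epimorphism $\Pi \to \AAA_5$. The homomorphisms $\Pi \to V \rtimes \AAA_5$ that
lift it form the $\FF_2$-space $L = Z^1(\Pi,V)$. For $v \in L$, choose preimages
$x_i \in \Gamma$ of the elements $v(t_i)$, and put
$\epsilon(v) = w(x) \in \{\pm 1\}$. The next lemma computes an Arf invariant. For
a related connection between spin lifting and parity, see Serre \cite{Sr}.

\begin{lemma}\label{arf}
There is no subspace $U$ of $L$ of order $|V|^k$ on which $\epsilon$ is
identically $-1$.
\end{lemma}

\begin{proof}
Let $a \in \Gamma^{2k}$ lie above the tuple given by $0 \in L$. Apply Lemma
\ref{count} with $N = E$ and $g = \pm 1$. The invariant characters are $1_E$ and
the character $\chi$ of degree $4$. Taking for $A_i$ the image of $a_i$ in the
spin representation, we find $\theta_\chi = g$. Hence $\epsilon$ takes the value
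$\pm 1$ exactly $(|V|^{2k-1} \pm |V|^k)/2$ times. That is,
\begin{equation}\label{gauss}
  |L| = |V|^{2k-1}, \qquad \sum_{v \in L}\epsilon(v) = |V|^k.
\end{equation}

For $u \in E^{2k}$, the element $w(ua)w(a)^{-1}$ is a product of conjugates of the
$u_i^{\pm 1}$ by fixed elements. Since $E$ has class $2$, collecting terms shows
that $Q(v) = \epsilon(0)\epsilon(v)$ satisfies
$$Q(v+v') = Q(v)Q(v')\beta(v,v')$$
for a bimultiplicative map $\beta : L \times L \to \{\pm 1\}$, which is
necessarily symmetric. Let $L_0$ be its radical. Squaring the sum in
\eqref{gauss} gives $|V|^{2k} = |L|\sum_{v \in L_0}Q(v)$. As $Q$ is a character on
$L_0$, it follows that $|L_0| = |V|$.

Suppose that $U$ exists. Then $Q = 1$ on $U$, and so $U \leq U^\perp$. Also
$|U^\perp| \leq |L||L_0|/|U| = |U|$, whence $U^\perp = U$. Therefore $\epsilon$
sums to zero on every coset of $U$ other than $U$ itself. This gives
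$\sum_{v \in L}\epsilon(v) = -|V|^k$, contrary to \eqref{gauss}.
\end{proof}

\begin{prop}\label{p=2}
For every $d \geq 2$ there are a finite $d$-generator group $X$ and an element
$z \in X'$ such that $w(x) \neq z$ for all generating tuples $x \in X^{2d}$.
\end{prop}

\begin{proof}
Let $F$ be free of rank $d$, and fix an epimorphism $\phi : F \to \AAA_5$. Let $X$
be the quotient of $F$ by the intersection of the kernels of all homomorphisms
$\psi : F \to \Gamma$ lifting $\phi$. Define $\bar{X}$ in the same way from the
homomorphisms $\bar\psi : F \to V \rtimes \AAA_5$ lifting $\phi$. Every $\bar\psi$
comes from some $\psi$, so $\bar{X}$ is a quotient of $X$. The kernel $W$ of
$\bar{X} \to \AAA_5$ embeds in a direct power of $V$, and so it is a direct sum of
copies of $V$.

Let $P = \langle (12)(34),(13)(24) \rangle$. Then $V$ is a free $\FF_2P$-module,
whence $H^2(P,W) = 0$ and $H^1(P,V) = 0$. So $\bar{X}$ has a subgroup $P_0$
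mapping isomorphically onto $P$, and each $\bar\psi$ maps $P_0$ to a $V$-conjugate
of $P$. Choose two elements of $X$ whose images generate $P_0$, and let $z$ be
their commutator. Each involution of $P$ has exactly two eigenvalues $-1$, so its
preimages in $\Spin(5)$ have order $4$. The preimage of $P$ in $\Gamma$ is
therefore a quaternion group, and $\psi(z) = -1$ for every $\psi$.

Suppose that $x \in X^{2d}$ generates $X$ and $w(x) = z$. Since $z$ is trivial in
$\bar{X}$, the tuple $x$ defines an epimorphism $\Pi \to \bar{X}$, with $k = d$.
Composing it with the maps $\bar\psi$ gives an injective linear map
$Z^1(F,V) \to L$. Its image $U$ has order $|V|^d$, and on $U$ we have
$\epsilon = w(\psi(x)) = \psi(z) = -1$. This contradicts Lemma \ref{arf}.
\end{proof}

By Proposition \ref{p=2} and Lemma \ref{force}, some finite $d$-generator group
has commutator width at least $d+1$. This completes the proof of Theorem
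\ref{main2}. It also shows that solvability cannot be omitted from Theorem
\ref{main1}(ii).

Finally, the first assertion of Corollary \ref{prof} follows from Theorem
\ref{main2} by compactness. For the second, apply Theorem \ref{main2}(i) with
$H = \gamma_{n-1}(G)$ in each finite quotient, and use induction on $n$ together
with the identity $[h_1h_2,y] = {}^{h_1}[h_2,y] \cdot [h_1,y]$. Compactness then
gives the same bound in $G$.

\end{document}
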